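\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\sss}{S^1\times S^3}\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\sign}{sign}\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\U}{U}\DeclareMathOperator{\SU}{SU}
\newtheorem{introthm}{Theorem}\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\title{Levine--Tristram invariants and cyclic surgery on knotted tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
If $p/q$ surgery on a locally flat essential torus in a homology $\sss$ has abelian fundamental group, we show that the Levine--Tristram invariants of the torus at $p$th roots of unity are bounded in terms of $p$. Consequently, up to $h$-cobordism, all but finitely many of the topological $4$-manifolds homotopy equivalent to a circle times a given lens space contain no locally flat torus carrying the fundamental group. The proof counts flat connections of higher rank on the exterior of the torus, which need not be smoothable.
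\end{abstract}
\maketitle

\section{Introduction}

The Levine--Tristram invariant of a classical knot is both the signature of a Hermitian form and a count of flat connections. Ruberman~\cite{Rub} extended the first description to dimension $4$. His invariant $\sigma_\alpha(X,T)$, $\alpha\in S^1$, is defined for a locally flat torus $T$ in a homology $\sss$, provided that $T$ is \emph{essential}, meaning that $H_1(T)\to H_1(X)$ is onto. Such a torus has a meridian and a longitude, and hence surgeries $X_{p/q}$ with first homology $\Z\oplus\Z_p$. We call the surgery \emph{cyclic} if this group is also its fundamental group.

A cyclic surgery on a classical knot is a lens space, and this leaves finitely many possibilities for the signatures of the knot at $p$th roots of unity. That reasoning fails for tori, because Freedman's work produces manifolds homotopy equivalent to $S^1\times L(p,q)$ with arbitrarily large $\rho$ invariants. We prove that the conclusion holds nevertheless.

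\begin{introthm}\label{A}
For each $p\ge2$ there are constants $C(p)$ and $R(p)$ with the following property. Let $T$ be a locally flat essential torus in a topological homology $\sss$, say $X$, and let $q$ be prime to $p$. If $|\sigma_\alpha(X,T)|>C(p)$ for some $\alpha$ with $\alpha^p=1$, then $\pi_1(X_{p/q})$ has a complex representation of dimension at most $R(p)$ with non-abelian image. In particular, the surgery is not cyclic. One may take $C(2)=0$ and $R(2)=2$.
\end{introthm}

Applied to the core of the surgery, this becomes a non-embedding theorem.

\begin{introthm}\label{B}
Let $L$ be a lens space with fundamental group $\Z_p$, $p\geq 2$. The closed topological $4$-manifolds homotopy equivalent to $S^1\times L$ fall into infinitely many $h$-cobordism classes. Those containing a locally flat torus that carries the fundamental group fall into finitely many. If $L=\R P^3$, those containing such a torus have vanishing Browder--Livesay invariant.
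\end{introthm}

The first assertion of Theorem~\ref{B} is known from surgery theory; compare~\cite{Wei,KS}. The obstruction in the second is special to dimension $4$, even though the fundamental group is abelian and no smoothness is assumed. Infinitely many of the manifolds without such a torus acquire one after connected sum with copies of $S^2\times S^2$. Moreover, for free involutions on spheres of dimension $4k+3\ge 7$, the Browder--Livesay invariant does not obstruct the existence of an invariant knot of codimension two~\cite{LdM}.

\subsection{Motivation and background}

Following Lin~\cite{Lin}, Herald~\cite{Her} and Heusener--Kroll~\cite{HK} showed that the signed number of irreducible flat $\SU(2)$ connections on a knot exterior, with prescribed meridional holonomy, changes by the jumps of the signature as that holonomy varies. Echeverria~\cite{Ech} defined the corresponding count for smooth tori, and Ma~\cite{Ma} compared it with Ruberman's invariant using periodic index theory. For smooth tori, the case $p=2$ of Theorem~\ref{A} is essentially this wall-crossing argument. Two further steps are needed in general.

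The first is to dispense with smoothness. The exterior of $T$ becomes smooth after connected sum with a simply connected manifold. This introduces unwanted self-dual cohomology, which we cancel by adding finitely many unknowns to the anti-self-duality equation. Near the flat connections, the modified equation has no other solutions. Detecting $\rho$ invariants with moduli spaces of energy zero goes back to Mati\'c~\cite{Mat} and Ruberman~\cite{Rub88}.

The second is to use higher rank, since the rank two argument gives no information when $p$ is odd. We move one eigenvalue of the holonomy of the surgery curve once around the circle, and follow the flat $\U(r)$ connections. As in work of Walker~\cite{Wal} and Boden--Herald~\cite{BH}, the count must be corrected by spectral flows at reducible connections. Our correction is a sum over trees, a form familiar from other wall-crossing problems~\cite{JS}. The outcome is a family of identities
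\begin{equation}\label{E:main}
\sum_{j_1,\dots,j_r\in\Z_p}\zeta^{\,j_1+\dots+j_r}\sum_{\Gamma}\ \prod_{\{i<k\}\in\Gamma}\bigl(\nu(j_k-j_i)+b_0(j_i,j_k)\bigr)=0 .
\end{equation}
Here $\zeta\ne1$ is a $p$th root of unity, $\Gamma$ runs over the trees with vertices $1,\dots,r$, the function $b_0$ does not depend on the torus, and $\nu$ is a periodic spectral flow. Ax's theorem on exponentials of power series~\cite{Ax} shows that these equations bound $\nu$. The signature is the difference of the functions $\nu$ for the two orientations of $X$.

\subsection{Notation and conventions}

Let $E$ be the exterior of $T$. The group $H_1(\partial E)$ has a basis $g,m,l$, where $g$ generates $H_1(X)$, $m$ is the meridian, and $l$ is null-homologous in $E$. The inclusion of the torus $g\times m$ in $E$ is a homology equivalence. Let $\gamma,\eta\in H^1(E)$ be dual to $g,m$. For $t,\alpha\in S^1$, let $\C_{t,\alpha}$ be the flat line bundle with holonomy $t$ on $g$ and $\alpha$ on $m$. We call tensoring with $\C_{t,1}$ \emph{twisting by $t$}.

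Let $E_0=T^2\times D^2$ be the exterior of $S^1\times(\text{unknot})$, with boundary identified with $\partial E$ by means of $g,m,l$. The classes $\gamma,\eta$ give a map $f\colon E\to E_0$ which is the identity on the boundary. The $0$-surgery is $V=E\cup -E_0$, and $f$ extends to a degree one homology equivalence $V\to T^2\times S^2$. Choose a connected hypersurface $M\subset V$ dual to $\gamma$, and let $W$ be $V$ cut open along $M$. Choose a smooth manifold $N$ with boundary $M$ over which $\eta$ extends to an isomorphism $\pi_1(N)\to\Z$, and put
\[
\rho_\alpha(M)=\sign(N)-\sign_\alpha(N).
\]
By definition~\cite{Rub}, $\sigma_\alpha(X,T)$ is the average of the one-sided limits of this function.

The manifold $Z=X_{p/q}$ is obtained by attaching $T^2\times D^2$ to $E$ so as to kill $\mu=pm+ql$. In Sections~\ref{S:covers}--\ref{S:trees} we fix $R\ge2$ and assume:
\begin{equation}\tag{H}\label{H}
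\text{every representation $\pi_1(Z)\to \mathrm{GL}_r(\C)$ with $r\le R$ has abelian image.}
\end{equation}

\section{Infinite cyclic coverings}\label{S:covers}

If $(t,\alpha)\ne(1,1)$, then $E_0$ and $\partial E$ are acyclic with coefficients in $\C_{t,\alpha}$, so $E$ is acyclic if and only if $V$ is. Call $\alpha\neq1$ \emph{regular} if they are acyclic for every $t\in S^1$.

\begin{lemma}\label{L:acyclic}
If $\alpha$ is sufficiently close to a $p$th root of unity and $(t,\alpha)\neq(1,1)$, then $E$ is acyclic with coefficients in $\C_{t,\alpha}$.
\end{lemma}

\begin{proof}
Suppose first that $\alpha^p=1$. Then $\C_{t,\alpha}$ extends to a non-trivial local system on $Z$. A non-zero class in $H^1(Z;\C_{t,\alpha})$ would give a non-abelian upper triangular representation, contrary to \eqref{H}. Poincar\'e duality and $\chi(Z)=0$ now show that $Z$ is acyclic. The local system is non-trivial on the attached $T^2\times D^2$, so $E$ is acyclic too. Acyclicity is an open condition, which takes care of all points except those near $(1,1)$. There the pair $(E,g\times m)$ is acyclic, because it is so at $(1,1)$, and the torus $g\times m$ is acyclic.
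\end{proof}

Let $V_\gamma$ be the infinite cyclic cover determined by $\gamma$. If $V$ is acyclic at $(t,\alpha)$ for some $t$, then $H_2(V_\gamma;\C_{1,\alpha})$ is a torsion $\C[t^{\pm1}]$-module. Its intersection form therefore vanishes. In particular,
\begin{equation}\label{E:W}
\text{for regular $\alpha$, the intersection form on $H_2(W;\C_{1,\alpha})$ is zero.}
\end{equation}

\begin{lemma}\label{L:nojump}
The function $\rho_\alpha(M)$ is constant near each $p$th root of unity. Hence it equals $\sigma_\alpha(X,T)$ there, and it vanishes near $1$.
\end{lemma}

\begin{proof}
Write $\alpha=\alpha_0e^{ih}$ with $\alpha_0^p=1$, and let $\mathcal O$ be the ring of germs at $0$ of complex-valued analytic functions of the real variable $h$. Arrange that $M$ is the preimage of $S^1\times S^2$ under $V\to T^2\times S^2$. The homology kernels of this map vanish with coefficients in $\C_{t,\alpha_0}$ for every $t\in S^1$, and hence also with coefficients in $\mathcal O$. Since $H_1(S^1\times S^2;\mathcal O)=0$, the Mayer--Vietoris sequence shows that
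\[
i_+-t\,i_-\colon H_1(M;\mathcal O)\longrightarrow H_1(W;\mathcal O)
\]
is an isomorphism for all $t\in S^1$, where $i_\pm$ are the two inclusions. Consider $e=(i_+-i_-)^{-1}i_+$ on the torsion submodule of $H_1(M;\mathcal O)$, which is finite dimensional over $\C$. As $e-t(e-1)$ is invertible for $|t|=1$, no eigenvalue of $e$ has real part $\frac12$.

By \eqref{E:W}, the linking form of $\partial W$ vanishes on torsion classes that die in $W$. Since $i_+(e-1)=i_-e$, the linking form $\lambda$ of $M$ satisfies $\lambda((e-1)x,(e-1)y)=\lambda(ex,ey)$, that is, $e+e^*=1$. The generalized eigenspaces with real part less than $\frac12$, and those with real part greater than $\frac12$, therefore span complementary isotropic submodules.

The intersection form of $N$ over $\mathcal O$ presents $\lambda$. It can be diagonalized with entries $0$ and $\pm h^k$. For each $k\ge1$, the sum of the signs of the entries $\pm h^k$ is the signature of the form induced by $\lambda$ on $\ker h^k/(\ker h^{k-1}+h\ker h^{k+1})$; compare~\cite{FL}. The two isotropic summands force this signature to vanish. So $\sign_\alpha(N)$ is constant near $h=0$.
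\end{proof}

\subsection{A stabilized anti-self-duality operator}\label{S:operator}

A compact $4$-manifold with vanishing Kirby--Siebenmann invariant becomes smoothable after connected sum with copies of $S^2\times S^2$~\cite[\S8.6]{FQ}. Using the $E_8$ manifold if necessary, we can choose a closed simply connected $P$ and a smooth structure on $E'=E\mathbin{\#}P$. This also smooths $V'=V\mathbin{\#}P$ and $Z'=Z\mathbin{\#}P$. Let $U\subset E'$ be the open punctured copy of $P$. We take $M$ to be smooth in $V'$ and disjoint from the closure of $U$. Let $\hat E$ be $E'$ with a flat cylindrical end attached.

Split $H^2_c(U;\R)=H^2(P;\R)$ into orthogonal positive and negative definite subspaces. Represent bases of them by closed forms $\omega^+_a$ and $\omega^-_a$ supported inside a compact smooth domain $K\subset U$, and fix $x\in K$.

Given a Hermitian bundle $L$ with connection, we extend a vector $v\in L_x$ to a section $\hat v$ over $K$ as follows. Cover $K$ by finitely many balls, and join $x$ to the points of each ball by a smooth family of paths in $U$. Transport $v$ along these paths, add the results with a partition of unity, and apply $(1+\nabla^*\nabla)^{-2}$ with Neumann boundary conditions. The last step makes $\hat v\in L^2_4$ depend smoothly on an $L^2_5$ connection. The construction is gauge equivariant and respects direct sums. If $L$ is flat then $\hat v$ is parallel, because $U$ is simply connected. For a tuple $\xi=(\xi_a)$ of vectors in $L_x$, write $\xi\omega^\pm=\sum\hat\xi_a\,\omega_a^\pm$, and define
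\[
D^\pm_L(a,\xi)=\bigl(d^*a,\ (da-\xi\omega^\pm)^\pm\bigr),\qquad a\in\Omega^1(L).
\]
Thus $D^-$ is $D^+$ for the opposite orientation. These operators are Fredholm on $V'$. They are Fredholm on $\hat E$ if $L$ is asymptotic to an acyclic flat bundle~\cite{APS,DonF}, and in that case small exponential weights make no difference.

Suppose that $L$ is flat. If $G=da-\xi\omega^+$ is anti-self-dual, then
\[
-\|G\|^2=\int\langle G\wedge G\rangle=\int\langle\xi\omega^+\wedge\xi\omega^+\rangle ,
\]
so $G$ and $\xi$ vanish. Hence $\ker D^+_L$ consists of the harmonic $1$-forms. The cokernel consists of the parallel sections, together with the self-dual harmonic forms that pair trivially with every $\xi\omega^+$. It follows that $D^\pm_L$ is invertible on $V'$ (or $\hat E$) whenever $V$ (or $E$) is acyclic with coefficients in $L$.

Now let $L_u$ be a path of bundles with connection. Twisting by $t$ gives a family of operators $D^\pm$ over the annulus of pairs $(u,t)$. If these are invertible on the boundary, let $c^\pm(L_u)$ be the relative first Chern number of the determinant line, that is, the signed number of points where the operator is singular. For a loop $L_u$ we use the Chern number over the torus. These numbers are homotopy invariant, and additive under concatenation and direct sums. They are unchanged by conjugating $L_u$, since conjugation reverses both the determinant line and the $t$ circle. By the linear gluing theorem~\cite[Chapter 3]{DonF}, they add when manifolds are joined along acyclic ends.

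Fix a point $\alpha_*$ just above $1$ in $S^1$. For regular $\alpha$, let $\nu^\pm(\alpha)$ be $c^\pm$ of the path of flat bundles from $\C_{1,\alpha_*}$ to $\C_{1,\alpha}$ that avoids $\C_{1,1}$. This may be computed on $\hat E$ or on $V'$, because $E_0$ is acyclic along the path. Conjugation gives $\nu^\pm(\alpha)=\nu^\pm(\bar\alpha)-\nu^\pm(\bar\alpha_*)$, and taking $\alpha=\bar\alpha_*$ shows that the last term is zero. By Lemma~\ref{L:acyclic}, the values of $\nu^\pm$ near $e^{2\pi ij/p}$ therefore define functions on $\Z_p$ with
\[
\nu^\pm(j)=\nu^\pm(-j),\qquad \nu^\pm(0)=0.
\]

\subsection{The signature as a Chern number}

The next result is a variant of the relation between periodic spectral flow and signatures in~\cite{MRS,Ma}. Using both orientations removes an Euler characteristic term.

\begin{proposition}\label{P:signature}
If $\alpha=e^{2\pi ij/p}$, then $\nu^+(j)-\nu^-(j)=\pm\,\sigma_\alpha(X,T)$.
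\end{proposition}

\begin{proof}
Let $N_\infty=N\cup W\cup W\cup\cdots$, and let $N'_\infty$ be the smooth end-periodic manifold obtained by using $W\mathbin{\#}P$ in place of $W$. Define $D^\pm_\alpha$ on $N'_\infty$ with coefficients in $\C_{1,\alpha}$, using all the translates of the forms $\omega_a^\pm$ and square summable $\xi$. For regular $\alpha$, the Fourier transform shows that the corresponding periodic operators on $V'_\gamma$ are invertible. Hence $D^\pm_\alpha$ is Fredholm, as in~\cite{Tau}.

We claim first that, with the same sign $\epsilon$ in both cases,
\begin{equation}\label{E:toeplitz}
\ind D^\pm_\alpha-\ind D^\pm_{\alpha_*}=\epsilon\,\nu^\pm(\alpha).
\end{equation}
A complex bundle over an annulus is trivial. So we can adjoin finitely many rows and columns to the family defining $\nu^\pm(\alpha)$ to make it invertible everywhere. We take them to be Fourier transforms of compactly supported sections on $V'_\gamma$. On each boundary circle the Schur complement of $D^\pm$ is a loop of invertible matrices, and the two winding numbers differ by $\nu^\pm(\alpha)$. Adjoin the translates of the same rows and columns to the operators on $N'_\infty$. This gives a path of Fredholm operators. At each endpoint its index is $\ind D^\pm$ plus the index of the Toeplitz operator of the Schur complement. The Toeplitz index theorem gives \eqref{E:toeplitz}.

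By Lemma~\ref{L:nojump}, it remains to show that for regular $\alpha$
\begin{equation}\label{E:L2}
\ind D^-_\alpha-\ind D^+_\alpha=\sign_\alpha(N).
\end{equation}
Let $\cH=\cH^+\oplus\cH^-$ be the $L^2$ harmonic $2$-forms on $N'_\infty$, with the intersection form. The harmonic projections of the forms $\xi\omega^\pm$ make up closed orthogonal subspaces $\Pi^\pm$ on which this form is uniformly definite. So there is an orthogonal splitting $\cH=\cH_0\oplus\Pi^+\oplus\Pi^-$. The cokernel of $D^\pm_\alpha$ is $\cH^\pm\cap(\Pi^\pm)^\perp$. Together with $\Pi^\pm$ it spans a maximal definite subspace, since this span projects onto $\cH^\pm$. Its dimension is therefore $b^\pm(\cH_0)$. The two kernels agree, so the left side of \eqref{E:L2} is $\sign\cH_0$.

Let $\cH_c\subset\cH_0$ be the image of the compactly supported cohomology of $N_\infty$. Suppose that $h\in\cH_0$ is orthogonal to $\cH_c$. Then $h$ pairs trivially with all compactly supported closed forms, so $h=d\beta$ for some form $\beta$, which need not be in $L^2$. Let $\psi$ be a cutoff function supported in the end and equal to $1$ near infinity, and regard $d(\psi\beta)$ as an $L^2$ form on $V'_\gamma$. As $D^+$ is invertible there, we can find $L^2$ data $(b,\xi)$ for which
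\[
G=d(\psi\beta)-db+\xi\omega^+
\]
is anti-self-dual. This form is closed and pairs trivially with the translates of the $\omega^-_a$. It lies in the cokernel of $D^-$, and so it is zero. Pairing with the $\omega^+_a$ gives $\xi=0$. Thus $h-d(\psi b)$ has compact support, and $h\in\cH_c$.

We have shown that $\cH_c^\perp\subset\cH_c$ inside $\cH_0$, so $\sign\cH_0=\sign\cH_c$. The latter is the twisted signature of $N\cup W\cup\dots\cup W$ with sufficiently many copies of $W$. By \eqref{E:W} and Novikov additivity, this is $\sign_\alpha(N)$.
\end{proof}

From now on we write $D$, $c$, $\nu$ and $\omega$ for $D^+$, $c^+$, $\nu^+$ and $\omega^+$.

\section{Flat connections on the exterior}\label{S:flat}

Let $I$ be a finite set of \emph{labels}, with a real \emph{weight} $\theta_i$ for each $i\in I$. We consider Hermitian bundles on $\hat E$ that are split over the end into line bundles indexed by $I$. The connections are required to be asymptotic to a sum of flat connections on these line bundles, with holonomies $e^{i\theta_i}$ around $\mu$. The other limiting holonomies are free to vary.

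If such a connection is flat, the holonomy of its determinant around $m$ is $\exp\bigl(i(\sum\theta_i+2\pi j)/p\bigr)$ for a unique $j\in\Z_p$, which we call its \emph{class}. Classes add under direct sums. A flat connection of rank one will be called a \emph{line}. Up to twisting, there is exactly one line of each weight and class.

\begin{lemma}\label{L:connected}
Flat connections with the same weights lie in the same path component of the space of connections if and only if they have the same class.
\end{lemma}

\begin{proof}
Extend each limiting line bundle over the copy of $T^2\times D^2$ in $Z'$, with curvature equal to $\theta_i$ times a fixed form on $D^2$. The core torus has finite order in $H_2(Z')$, so the resulting bundle has torsion $c_1$ and vanishing $c_2$. Its first Chern class determines and is determined by $j$, because changing $j$ by one tensors the determinant with a flat bundle whose Chern class generates $H^2(Z)=\Z_p$.

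If the classes agree, then the bundles on $Z'$ are isomorphic. Each splitting over $T^2\times D^2$ is a map from a torus to a flag manifold, and is null-homotopic since its line bundles have degree zero. So the isomorphism can be chosen to respect the splittings, and we can join the connections linearly.
\end{proof}

The class is thus defined on every component that contains a flat connection.

\begin{lemma}\label{L:abelian}
If $r\le R$ and $\varphi\colon\pi_1(E)\to\U(r)$ sends $\mu$ sufficiently close to the identity, then $\varphi$ has abelian image.
\end{lemma}

\begin{proof}
Otherwise there are non-abelian representations $\varphi_n$ converging to one that kills $\mu$. By \eqref{H} the limit $\varphi$ is a sum of characters of $\pi_1(Z)$. Let $\varphi_n'$ be the abelian representation that agrees with $\varphi_n$ on $g$ and $m$. It also converges to $\varphi$. After rescaling, a subsequence of $\varphi_n(\varphi_n')^{-1}-1$ converges to a non-zero cocycle for $\operatorname{ad}\varphi$ that vanishes on $g$ and $m$. This is a non-zero element of $H^1(E,g\times m;\operatorname{ad}\varphi)$. But that group vanishes for each character occurring in $\operatorname{ad}\varphi$, by Lemma~\ref{L:acyclic} and the homology equivalence $g\times m\to E$.
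\end{proof}

\subsection{The equation}

Fix $2\le r\le R$ and a small $\varepsilon>0$. Put $\theta_i=i\varepsilon$ for $1\le i<r$, and let $\theta_r$ increase from $r\varepsilon$ to $2\pi$ as a parameter $s$ goes from $0$ to $1$. The $r$ holonomies are distinct for every $s$.

For $I\subset\{1,\dots,r\}$, let $\mathcal B_I$ be the space of isomorphism classes of triples $(s,A,\xi)$. Here $A$ is a connection as above, equipped with a frame of each limiting line bundle at a base point, and $\xi=(\xi_a)$ is a tuple of skew-Hermitian endomorphisms of the fiber at $x$. We require $A$ to approach its limit in $L^2_5$ with a small exponential weight. This is the usual framework for cylindrical ends~\cite{MMR,DonF}. The space $\mathcal B_I$ is a Hilbert manifold over $[0,1]$, and
\begin{equation}\label{E:asd}
(F_A-\xi\omega)^+=0
\end{equation}
is a Fredholm equation on it. The equation is invariant under twisting, which acts freely, and under the torus $\U(1)^I$, which changes the frames. A configuration is \emph{irreducible} if its stabilizer in $\U(1)^I$ consists of scalars. Every configuration is a direct sum of irreducible ones, indexed by a partition of $I$. The flat connections, with $\xi=0$, form a compact set of solutions.

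\begin{lemma}\label{L:isolated}
Near the flat connections, \eqref{E:asd} has no other solutions.
\end{lemma}

\begin{proof}
Suppose that solutions $(A_n,\xi_n)$ converge to a flat connection $A$, with $\delta_n=\|F_n\|_{L^2}+|\xi_n|>0$. The integral $\int\langle F\wedge F\rangle$ is locally constant on $\mathcal B_I$, because the limiting connections are flat. So it vanishes for $A_n$. Since $G_n=F_n-\xi_n\omega$ is anti-self-dual, this gives
\begin{equation}\label{E:energy}
\|G_n\|^2+\int\langle\xi_n\omega\wedge\xi_n\omega\rangle=2\int\langle F_n\wedge\xi_n\omega\rangle .
\end{equation}
The extension $v\mapsto\hat v$ converges to parallel extension, and the $\omega_a$ span a positive definite subspace. So the left side is at least a positive constant times $\delta_n^2$.

The equations $d_{A_n}F_n=0$ and $F_n^+=(\xi_n\omega)^+$ bound $F_n/\delta_n$ in $L^2_4$ on compact sets, by elliptic estimates. A subsequence converges locally uniformly to a $d_A$-closed form $\phi$. Sweep out a smooth map $S^2\to U$ by based loops, with $A_n$-holonomies $h_n(u)$, so that $h_n(0)=h_n(1)=1$. Then $h_n^{-1}h_n'$ is the integral along the loop of the curvature transported to the base point, and it is $O(\delta_n)$. Since $h_n=1+O(\delta_n)$, the integral of $h_n^{-1}h_n'$ over $u$ is $O(\delta_n^2)$. In the limit, $\phi$ has zero period on the sphere.

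As $U$ is simply connected, $\phi$ is exact on $U$. The right side of \eqref{E:energy} is therefore $o(\delta_n^2)$, a contradiction.
\end{proof}

We work from now on in small neighborhoods of the flat connections on which the Fredholm map in \eqref{E:asd} is proper.

At a line, with $s$ fixed, the kernel of the linearized equation consists of the classes in $H^1(E;\R)$ that vanish on $\mu$. This is the twisting direction $\R\gamma$. An element of the cokernel is a bounded closed self-dual form, orthogonal to the $\omega_a$, whose limit in $H^2(\partial E)$ pairs trivially with the classes vanishing on $\mu$. The limit also pairs trivially with the image of $H^1(E)$, which consists of the classes vanishing on $l$. So the limit is zero, the form is in $L^2$, and it vanishes by the choice of the $\omega_a$. Thus lines are cut out transversely.

At a sum of lines, the off-diagonal part of the linearization is a sum of operators $D_L$. These have index zero, because they are invertible at $s=0$. By Lemma~\ref{L:connected}, the irreducible solutions for fixed $s$ have expected dimension zero, modulo frames and twisting.

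\begin{lemma}\label{L:orient}
The determinant lines of the deformation complexes can be oriented so that lines count positively, and so that the orientation at a direct sum is the product of the orientations of the summands with the complex orientation of the off-diagonal part.
\end{lemma}

\begin{proof}
The statement prescribes an orientation at each sum of lines. It suffices to show that the determinant line is orientable, and that sums of lines in the same component determine the same orientation. The product rule then follows by deforming each summand to a sum of lines. All the indices involved are even, so the order of the summands is immaterial.

Extend connections over $Z'$ as in Lemma~\ref{L:connected}. On $T^2\times D^2$, the deformation complex is a sum of complex-linear pieces and copies of one fixed real complex. The space of the variables $\xi$ has a gauge invariant orientation. Excision therefore identifies our orientation line with that of the anti-self-duality complex on $Z'$, compatibly with the decomposition at a sum of lines.

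We now use two theorems of Donaldson~\cite[\S3]{Don}; see also~\cite{JTU}. The latter line is orientable for every unitary bundle on a closed oriented $4$-manifold. Also, the orientations defined by two splittings $L_0\oplus L_1\cong L_0'\oplus L_1'$ differ by $(-1)^{d\cdot d}$, where $d=c_1(L_0)-c_1(L_0')$. Our Chern classes are torsion, so this sign is $+1$. Any two sums of lines of the same class are related by changing two summands at a time.
\end{proof}

\subsection{Perturbations}

By Lemmas~\ref{L:acyclic} and~\ref{L:abelian}, we can take $\varepsilon$ so small that the following holds whenever $r\notin I$ or $s$ is near $0$ or $1$: every solution is a sum of lines, and the operator $D$ for each pair of these lines is invertible, however they are twisted.

Call an irreducible solution with $r\in I$ a \emph{block}, and let $\mathcal M_I$ be the space of blocks modulo frames and twisting, with $s$ varying. Let $B$ be a block, and let $A$ be a line whose label is not in $I$. The off-diagonal part of the linearized equation at $(B\otimes\C_{t,1})\oplus A$, together with the gauge fixing condition, is a complex-linear operator. We call it the \emph{normal operator}. It is a compact perturbation of $D$ with coefficients in $\Hom(A,B)\otimes \C_{t,1}$. We keep this terminology after perturbing the equation.

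\begin{proposition}\label{P:generic}
The equations \eqref{E:asd} have arbitrarily small invariant compact perturbations, compatible with direct sums, and trivial when $|I|=1$, when $r\notin I$, and when $s$ is near $0$ or $1$, with the following properties.
\begin{enumerate}
\item Each $\mathcal M_I$ is a transversely cut out oriented $1$-manifold.
\item The normal operators are invertible except at finitely many triples $(B,A,t)$, called walls, where the determinant has a transverse zero. The walls occur at distinct values of $s$, and at regular points of $s\colon\mathcal M_I\to[0,1]$.
\item The space $\mathcal M_I$ is compact, except for one half-open arc converging to each wall whose labels make up $I$.
\item There is a universal sign $\kappa$ such that, as $s$ increases through a wall of local degree $e$, the signed number of points on this arc changes by $-\kappa\,e\sign(B)$.
\end{enumerate}
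\end{proposition}

\begin{proof}
We use induction on $|I|$, with $r\in I$, keeping the perturbations so small that all solutions stay inside the chosen neighborhoods. Compatibility prescribes the perturbation on reducible configurations. In an equivariant chart these form a finite union of sums of weight spaces, so the prescribed perturbation extends by inclusion--exclusion. Patch the extensions with a partition of unity, and average. Every reducible solution is now the sum of a block and some lines.

Consider the normal operators for $B\in\mathcal M_{I-\{k\}}$ and a line $A$ with label $k$. At an end of $\mathcal M_{I-\{k\}}$, the block $B$ converges to a wall $B'\oplus A'$. The normal operator converges to the sum of those for $(B',A)$ and $(A',A)$. The first is invertible because walls occur at distinct values of $s$, and the second by the choice of $\varepsilon$. So the singular set is a compact subset of the surface of pairs $(B,t)$, disjoint from the other reducible strata. Near this set, add a finite rank term that is complex linear in the off-diagonal variables. A generic choice achieves (2), provided that $s$ is a Morse function on the relevant compact part of $\mathcal M_{I-\{k\}}$. We arrange this at the previous stage.

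Suppose that blocks converge to a reducible solution $B\oplus A_1\oplus\dots\oplus A_n$. Each pair $(B,A_i)$ must be a wall. For otherwise the linearization would be invertible normal to the fixed set of the circle that rotates $A_i$, and all nearby solutions would be fixed by that circle. Hence $n=1$.

At a wall, the kernel and cokernel of the normal operator are complex lines. The equivariant Kuranishi model is
\[
z\,\Delta(s,t,|z|^2)=0,\qquad z\in\C,
\]
where $\Delta(\cdot,\cdot,0)$ has a transverse zero of degree $e$. So the irreducible solutions form one transversely cut out arc, parameterized by $|z|^2$. This proves (3).

By Lemma~\ref{L:orient}, the sign of a point on the arc is $\sign(B)$ times the sign of the Jacobian of $\Delta$ in $(t,|z|^2)$, up to a sign that depends only on the conventions in this local model. As $s$ passes the wall, the degree of $\Delta(s,\cdot,\cdot)$ on a small half-disk changes by $e$, again up to a fixed sign. This proves (4). Finally, a generic perturbation near a compact set of irreducible solutions achieves (1) and the Morse condition.
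\end{proof}

\subsection{Spectral flow between the summands}

For each set of labels $I$ and each $s$, let $O_I(s)$ be the sum of the untwisted lines of class zero. If $B$ is a block or a line, then $B^{\oplus p}$ has class zero. By Lemma~\ref{L:connected}, which allows repeated weights, there is a path of connections from $O_I(s)^{\oplus p}$ to $B^{\oplus p}$. We call such a path a \emph{lift} of $B$. We always precede it by the path from $O_I(0)^{\oplus p}$ to $O_I(s)^{\oplus p}$.

Let $A$ be a line whose label $k<r$ is not a label of $B$, and suppose that $(B,A)$ is not on a wall. Lifts of $A$ and $B$ give a path of $\Hom$ bundles ending at $\Hom(A,B)^{\oplus p^2}$. Follow the corresponding family of operators $D$ by the linear path to $p^2$ copies of the normal operator. Define $n(B,A)$ to be $p^{-2}$ times the Chern number of the resulting family.

For two lines, $n$ is symmetric, by conjugation. If $B$ and its lift vary continuously, then $n(B,A)$ is constant, except that it jumps by $e$ at a wall. On the arc issuing from a wall $B\oplus A$, use the sum of the lifts. Then, near the wall,
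\begin{equation}\label{E:add}
n(B_{\mathrm{new}},A')=n(B,A')+n(A,A').
\end{equation}

\begin{lemma}\label{L:n}
\begin{enumerate}
\item Changing the lift of $B$ changes $n(B,A)$ by an amount that depends on the label of $A$, but not on its class.
\item There is a function $b_0$ on $\Z_p\times\Z_p$, depending only on $p$, on $q$ modulo $p$, and on the orientation of the basis $g,m,l$, with the following property. For lines $A_j$ and $A'_{j'}$ of classes $j,j'$ and small weights $0\le\theta<\theta'$,
\[
n(A'_{j'},A_j)=\nu(j'-j)+b_0(j,j')+u(j)+u'(j')
\]
for some functions $u$ and $u'$.
\end{enumerate}
\end{lemma}

Part (2) also applies at $s=1$, where we regard a line of weight $2\pi$ and class $j$ as a line of weight $0$ and class $j+1$.

\begin{proof}
Two lifts differ by a loop $\ell$, and $n$ changes by $p^{-2}c(\Hom(A^{\oplus p},\ell))$. This depends only on the path component of $A^{\oplus p}$, which is the same for all classes. This proves (1).

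For (2), apply Lemma~\ref{L:connected} to $E_0$ to get a path $\ell_j$ from $A_0^{\oplus p}$ to $A_j^{\oplus p}$, and pull it back to $\hat E$ by $f$. By (1), we may take the lift of $A_j$ to be that of $A_0$ followed by $\ell_j$. Then
\[
n(A'_{j'},A_j)=n(A'_{j'},A_0)+p^{-1}c\bigl(\Hom(\ell_j,A'_{j'})\bigr).
\]
The endpoints of the last path are $p$-fold multiples of flat line bundles. Close it up to a loop $\Lambda$ using multiples of the bundles $\C_{1,\alpha}$ with $\alpha\ne1$. Then
\[
c\bigl(\Hom(\ell_j,A'_{j'})\bigr)=p\bigl(\nu(j'-j)-\nu(j')\bigr)+c(\Lambda).
\]
It remains to show that $c(\Lambda)$ is independent of $E$.

The loop $\Lambda$ is pulled back from $E_0$ and has acyclic limits. So it defines a family on $V'=E'\cup-E_0$, whose Chern number is the sum of the Chern numbers on the two pieces. Let $\mathbb L$ be the bundle of this family, over the product of $V'$ with the parameter torus. By the families index theorem~\cite{AS}, the index of $d^*\oplus d^+$ has Chern character $-\int_{V'}(2+y)\operatorname{ch}\mathbb L$ for some $y\in H^4(V';\Q)$. Since $E_0\simeq T^2$, the class $\operatorname{ch}\mathbb L$ has no component of degree four along $V'$. So the first Chern class of the index is a multiple of that of $\mathbb L$ restricted to $x$ times the parameter torus. That restriction is pulled back from the loop, so it is trivial. The variables $\xi$ contribute copies of the same trivial bundle.

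Thus $c(\Lambda)$ is the negative of the Chern number on $-E_0$, and we put $b_0(j,j')=c(\Lambda)/p$. By continuity, one choice serves for all small weights. Replacing $m$ by $m+l$ shows that only $q$ modulo $p$ matters.
\end{proof}

\section{Counting with trees}\label{S:trees}

Given symmetric weights $n_{ik}$ on a finite set, let $\tau(n)$ be the sum, over all trees with that vertex set, of the product of the weights of the edges. For a single vertex, $\tau=1$. The derivative of $\tau$ with respect to $n_{ik}$ is obtained by merging the vertices $i$ and $k$ and adding their weights to each other vertex. This is the deletion--contraction rule.

Fix a $p$th root of unity $\zeta\ne1$. Suppose that each vertex $i$ of a set $J$ carries a variable $j_i\in\Z_p$, and that $n_{ik}$ is a function of $j_i$ and $j_k$. The \emph{twisted sum} over $J$ is $\sum_j\zeta^{\sum j_i}\tau(n)$. Write $F_r$ for the left side of \eqref{E:main}, which is a twisted sum on $r$ vertices.

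\begin{lemma}\label{L:shift}
Suppose that the twisted sum vanishes on every non-empty subset of $J$. Adjoin a vertex $*$, with weights $n_{*k}(j_k)$. Then $\sum_j\zeta^{\sum j_k}\tau(n)$, formed with trees on $J\cup\{*\}$, is unchanged when constants $u_k$ are added to the $n_{*k}$.
\end{lemma}

\begin{proof}
Removing $*$ breaks a tree into branches, each attached to $*$ by one edge. So the sum is a sum over partitions of $J$ of products, in which a part $J'$ contributes
\[
\sum_{j}\zeta^{\sum_{k\in J'}j_k}\;\tau(n|_{J'})\sum_{k\in J'}n_{*k}(j_k).
\]
This changes by $\sum_{k\in J'}u_k$ times the twisted sum over $J'$.
\end{proof}

\begin{proposition}\label{P:identity}
Under hypothesis \eqref{H}, we have $F_r=0$ for $1\le r\le R$.
\end{proposition}

\begin{proof}
We use induction on $r$, starting from $F_1=\sum\zeta^j=0$. Consider a twisted sum on $r'\le r$ vertices whose weights differ from those in \eqref{E:main} by terms that depend on a single variable. Such a sum equals $F_{r'}$. Indeed, arguing by induction on $r'$, we can remove the extra terms one vertex at a time, by fixing the variable at that vertex and applying Lemma~\ref{L:shift}. In particular, by Lemma~\ref{L:n}(2), the twisted sum of the numbers $n$ over the lines with labels in any non-empty subset of $\{1,\dots,r-1\}$ is zero.

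Fix lifts of these lines. For a block $B\in\mathcal M_I$ of class $j(B)$, put
\[
w(B)=\sum\zeta^{\,j(B)+\sum j_k}\;\tau(\kappa n).
\]
The sum is over all choices of a line $A_k$, of class $j_k$, for each label $k\notin I$, and the vertices are $B$ and the $A_k$. By Lemmas~\ref{L:n}(1) and~\ref{L:shift}, $w(B)$ does not depend on the lift of $B$. So $w$ is a locally constant function on $\mathcal M_I$ away from the walls.

At a wall $(B,A,t)$, the only weight that changes is $\kappa n(B,A)$, and it jumps by $\kappa e$. By deletion--contraction and \eqref{E:add}, $w(B)$ jumps by $\kappa e\,w(B_{\mathrm{new}})$. By Proposition~\ref{P:generic}(4), the new arc cancels this jump in the total
\[
\sum_{I\ni r}\ \sum_{B\in\mathcal M_I,\ s(B)=s}\sign(B)\,w(B).
\]
The oriented $1$-manifolds $\mathcal M_I$ have no other ends, so the total is the same at $s=0$ and $s=1$.

At both values, the only blocks are the $p$ lines with label $r$, and they count positively. At $s=0$ the total is $\kappa^{r-1}F_r$. At $s=1$, the line of class $j$ has become the line of weight $0$ and class $j+1$, so the total is $\zeta^{-1}\kappa^{r-1}F_r$. Since $\zeta\ne1$, we conclude that $F_r=0$.
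\end{proof}

\subsection{The leading terms}

Regard $F_r$ as a polynomial in the values of $\nu$. Its degree is at most $r-1$, and its homogeneous part of degree $r-1$ is
\[
P_{r,\zeta}(\nu)=\sum_{j_1,\dots,j_r}\zeta^{\sum j_i}\,\tau\bigl(\nu(j_k-j_i)\bigr).
\]

\begin{lemma}\label{L:ax}
Let $\beta\colon\Z_p\to\R$ be even, with $\beta(0)=0$. If $P_{r,\zeta}(\beta)=0$ for all $r\ge2$ and all $p$th roots of unity $\zeta\ne1$, then $\beta=0$.
\end{lemma}

\begin{proof}
If $\beta\ne0$ then it is not constant, so $\hat\beta=\sum_d\beta(d)\zeta^d$ is non-zero for some $\zeta\ne1$. Let $x$ be a formal variable, and let $f_j\in x\C[[x]]$, $j\in\Z_p$, be the unique solution of
\[
f_j=x\zeta^je^{y_j},\qquad y_j=\sum_k\beta(k-j)f_k .
\]
This is the usual recursion for rooted trees: $f_j$ is the exponential generating function of the weighted trees whose root has variable $j$. Hence $\sum_jf_j=\sum_rP_{r,\zeta}(\beta)\,x^r/(r-1)!=0$, and so
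\begin{equation}\label{E:relation}
\sum_j\zeta^je^{y_j}=0 .
\end{equation}

Let $v_1,\dots,v_k$ be a basis of the additive group generated by the $y_j$. Ax's theorem~\cite{Ax} states that if $v_1,\dots,v_k\in x\C[[x]]$ are linearly independent over $\Q$, then the $v_i$ and $e^{v_i}$ generate a field of transcendence degree at least $k$ over $\C(x)$. In our case the recursion shows that each $y_j$, and hence each $v_i$, lies in $\C(x,e^{v_1},\dots,e^{v_k})$. So the $e^{v_i}$ are algebraically independent.

The distinct series among the $e^{y_j}$ are distinct Laurent monomials in the $e^{v_i}$, and are therefore linearly independent. But $y_j=\hat\beta\zeta^jx+\cdots$, so equal series have equal coefficients in \eqref{E:relation} and cannot cancel. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Lemma~\ref{L:ax} and compactness, there is $R(p)\geq 2$ such that the $P_{r,\zeta}$ with $2\le r\le R(p)$ have no common zero on the unit sphere in the space of even functions vanishing at $0$. Suppose that \eqref{H} holds with $R=R(p)$. Then $\nu^+$ satisfies \eqref{E:main} for all $r\le R(p)$ and all $\zeta\ne1$, by Proposition~\ref{P:identity}. For given $p$ there are finitely many possibilities for $b_0$. If $\nu^+$ were sufficiently large, the leading term would dominate in one of these equations. So $\nu^+$ is bounded in terms of $p$. Reversing the orientation of $X$ gives the same bound for $\nu^-$, and Proposition~\ref{P:signature} then bounds $\sigma_\alpha(X,T)$.

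For $p=2$, take $r=2$ and $\zeta=-1$. Equation \eqref{E:main} reads
\[
2\nu(1)=\sum_{j,j'}(-1)^{j+j'}b_0(j,j').
\]
It holds in particular for $E_0$, where $\nu=0$. So the right side vanishes, and $\nu^\pm(1)=0$. Hence $\sigma_{-1}(X,T)=0$.
\end{proof}

\section{Examples: homotopy $S^1\times L$}

Let $Z$ be a closed topological $4$-manifold homotopy equivalent to $S^1\times L$, where $\pi_1(L)=\Z_p$. For a character $\chi$ of $\Z_p$, let $\rho_\chi(Z)$ be the $\rho$ invariant of a hypersurface $Y$ dual to a generator $\gamma$ of $H^1(Z)$. The infinite cyclic cover has no second homology with coefficients in $\C$ or $\C_\chi$, so this does not depend on $Y$. For $p=2$ it is, up to sign, the Browder--Livesay invariant.

\begin{proposition}\label{P:core}
Suppose that $Z$ contains a locally flat torus $T'$ carrying $\pi_1(Z)$. Then $Z=X_{p/q}$ for a locally flat essential torus $T$ in a homology $\sss$. Moreover, there is a lens space $L'$ with fundamental group $\Z_p$ such that
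\[
\rho_\chi(Z)=\sigma_{\chi(m)}(X,T)+\rho_\chi(L').
\]
\end{proposition}

\begin{proof}
The torus generates $H_2(\Z\times\Z_p)=\Z_p$, and hence generates $H_2(Z)=\Z_p$. In particular, its normal bundle~\cite[\S9.3]{FQ} is trivial. Let $E$ be its exterior and $\mu$ its meridian. The Thom class maps to a generator of $H^2(Z)$, so $H^2(E)$ injects into $H^3(Z,E)\cong H^1(T')$. Thus $H_1(E)$ is torsion free. It is an extension of $\Z\oplus\Z_p$ by the infinite cyclic group generated by $\mu$, so $H_1(E)=\Z^2$ and $\mu$ is $p$ times a primitive class.

The map $H_1(\partial E)\to H_1(E)$ is onto. We can therefore choose a basis $g,m,l$ of $H_1(\partial E)$ in which $l$ generates the kernel, $\gamma(g)=1$ and $\mu=pm+ql$. Filling $E$ along $m$ gives a manifold $X$ with $H_1(X)=\Z$ and Euler characteristic zero. This is a homology $\sss$, and the core $T$ of the filling is essential.

Choose a hypersurface in $E$ dual to $\gamma$, with boundary $m\times l$. Its Dehn fillings along $\mu$ and $l$ are hypersurfaces $Y\subset Z$ and $M\subset V$, and the union of the two filling solid tori is a lens space $L'$. The standard cobordism from $Y$ to $M\sqcup L'$ has vanishing ordinary and twisted signatures, by Wall's non-additivity formula~\cite{WallN}. Indeed, with trivial coefficients two of the three Lagrangians in $H_1(m\times l)$ coincide, and for $\chi\ne1$ this torus is acyclic. The formula follows from Lemma~\ref{L:nojump}.
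\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
By Theorem~\ref{A} and Proposition~\ref{P:core}, the invariants $\rho_\chi(Z)$ take finitely many values on the manifolds that contain such a torus. They vanish when $p=2$, since $\rho_\chi(\R P^3)=0$.

The rest is standard surgery theory. The group $\Z\times\Z_p$ is good, so the surgery exact sequence holds~\cite[\S11.3]{FQ}. Only finitely many normal invariants of $S^1\times L$ have signature zero. There is a splitting~\cite{Ran}
\[
L_5^h(\Z[\Z\times\Z_p])\cong L_5^h(\Z[\Z_p])\oplus L_4^{\mathrm{proj}}(\Z[\Z_p]).
\]
The first summand is finite. On the second, the multisignature to the real representation ring has finite kernel and cokernel~\cite[\S13A]{Wall}. The projection to this summand is given by cutting a normal cobordism along a hypersurface dual to $\gamma$. So an element $a$ changes $\rho_\chi$ by $\pm(\sign a-\sign_\chi a)$.

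These changes are unbounded, which gives infinitely many $h$-cobordism classes. The elements that change no $\rho_\chi$ contain the image of $L_5(\Z[\Z])$ with finite index, and that image acts trivially on the topological structure set. Hence each value of the $\rho$ invariants is taken by finitely many $h$-cobordism classes.
\end{proof}

The manifolds obtained from $S^1\times L$ by the action of $L_5$ are related to it by cobordisms with trivially attached $2$-handles on each side. They become homeomorphic to it after connected sum with copies of $S^2\times S^2$, which justifies the remark in the introduction. Their $p$-fold covers with fundamental group $\Z$ are homeomorphic to $\sss$~\cite{FQ}. So for every $p\ge2$ there are infinitely many free topological actions of $\Z_p$ on $\sss$ that preserve no oriented locally flat essential torus.

In the product case $(X,T)=S^1\times(Y,K)$, Theorem~\ref{A} shows without geometrization that the $3$-manifolds with fundamental group $\Z_p$ have only finitely many $\rho$ invariants; compare Gadgil~\cite{Gad}. One might expect that a manifold as in Proposition~\ref{P:core} always has the $\rho$ invariants of a lens space. We have proved this only for $p=2$.

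\end{document}
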